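\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}{Assumption}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Sd}{S^{d-1}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\1}{\mathbf 1}
\newcommand{\e}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Half-space discrepancy in high dimension]{The sharp constant for the half-space discrepancy of random points in high dimension}
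\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $N$ independent points in $\R^d$, the largest difference between the empirical and the true mass of a half-space is $O(\sqrt{d/N})$, by Vapnik--Chervonenkis theory. This quantity is the multivariate Kolmogorov--Smirnov statistic and the noise level of projection pursuit.

We determine its leading constant. When $d\to\infty$ and $N/d\to\infty$, at arbitrary rates, the discrepancy is $(\kappa+o(1))\sqrt{d/N}$, where
\[
\kappa=\frac1{\sqrt{2\pi}}+\frac{\sqrt\pi}4+\frac{\log(1+\sqrt2)}{2\sqrt\pi}=1.0906\ldots
\]
The constant is the same for every log-concave law, in particular for the uniform law on any convex body, for every elliptical law, and for product laws with bounded third moments. Under the same hypotheses, the smallest training error of a half-space on random labels is $\frac12-(\kappa+o(1))\sqrt{d/N}$.

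The value of $\kappa$ comes from the maximum of L\'evy's Brownian motion on the sphere, which we compute from the zero-temperature Parisi formula. Universality is proved by Gaussian comparison. Its main input is a decomposition of \emph{every} linear marginal of a log-concave measure into a part taken from a family of subexponential size and an almost independent, almost Gaussian part.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X_1,\dots,X_N$ be independent points with law $P$ on $\R^d$, and let $P_N$ be their empirical measure. Write $\cH_d$ for the family of half-spaces
\[
H(u,t)=\{x\in\R^d:\ip ux\le t\},\qquad u\in\Sd,\ t\in\R .
\]
The \emph{half-space discrepancy} of the sample is
\[
D_N=\sup_{H\in\cH_d}|P_N(H)-P(H)|.
\]
It is the largest Kolmogorov--Smirnov statistic among all one-dimensional projections of the data \cite{BM}. It therefore measures how much apparent structure a search over projections finds in pure noise \cite{DF,Huber,BKN}. For the uniform law on a sphere it is the spherical cap discrepancy.

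A companion quantity arises when the points carry independent uniform labels $y_i\in\{-1,1\}$, independent of the points. The smallest training error of a half-space is
\[
\mathrm{Err}_N=\min_{H\in\cH_d}\frac1N\#\{i: y_i\ne 2\cdot\1_H(X_i)-1\}.
\]
It is the ground state energy of the perceptron, as studied by Gardner and Derrida \cite{GD}. Equivalently, $1-2\E\,\mathrm{Err}_N$ is the Rademacher complexity of linear classifiers.

Both $D_N$ and $\frac12-\mathrm{Err}_N$ have expectation at most $C\sqrt{d/N}$ \cite{VC,Dudley,Haussler}. The chaining argument behind this bound loses constant factors. It does not tell whether $\sqrt{N/d}\,D_N$ has a limit in high dimension, what the limit is, or how it depends on $P$. To our knowledge these questions have not been answered even for Gaussian data. We answer them for three large classes of laws.

\subsection{Main result}

We work under any one of the following assumptions.

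\begin{assumption}\label{aLC}
$P$ has a log-concave density.
\end{assumption}

\begin{assumption}\label{aEll}
$P$ is an invertible affine image of a rotation invariant law with no atom at the origin.
\end{assumption}

\begin{assumption}\label{aProd}
$P$ is an invertible affine image of a product law whose coordinates have mean zero, variance one and third absolute moments at most $L$.
\end{assumption}

Here $L$ is a fixed number. The three assumptions cover, for instance, the uniform law on a simplex, the multivariate Cauchy law and the uniform law on $\{0,1\}^d$, respectively. Define
\begin{equation}\label{kappa}
\kappa=\frac1{\sqrt{2\pi}}\Big(1+\int_0^{\pi/4}\sqrt{\cot\theta}\,d\theta\Big)
=\frac1{\sqrt{2\pi}}+\frac{\sqrt\pi}4+\frac{\log(1+\sqrt2)}{2\sqrt\pi}.
\end{equation}
The integral equals $\int_0^1 2(1+y^4)^{-1}dy$, by the substitution $\tan\theta=y^2$.

\begin{maintheorem}\label{main}
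For every $\e>0$ there is $M=M(\e,L)$ with the following property. Let $d\ge M$ and $N\ge Md$, and let $P$ satisfy one of Assumptions \ref{aLC}--\ref{aProd}. Then, with probability at least $1-6e^{-\e^2d/2}$,
\[
\Big|D_N-\kappa\sqrt{d/N}\Big|\le\e\sqrt{d/N}
\qquad\text{and}\qquad
\Big|\mathrm{Err}_N-\frac12+\kappa\sqrt{d/N}\Big|\le\e\sqrt{d/N}.
\]
\end{maintheorem}

The constant is identified through a single Gaussian field. Put
\[
\rho(u,v)=\frac1\pi\arccos\ip uv,\qquad u,v\in\Sd,
\]
and let $B$ be the centered Gaussian field on $\Sd$ with
\[
\E B(u)B(v)=\frac1{2\pi}\arcsin\ip uv,\qquad\text{so that}\qquad \E(B(u)-B(v))^2=\rho(u,v).
\]
Up to an additive centered random constant, $\sqrt\pi B$ is L\'evy's Brownian motion on the sphere.

\begin{maintheorem}\label{levy}
Let $b_d=\E\sup_{u\in\Sd}B(u)$. Then $b_d/\sqrt d\to\kappa$ as $d\to\infty$.
\end{maintheorem}

We add two remarks on the scope of these statements.
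\begin{itemize}
\item[1.] Some assumption on $P$ is needed, and isotropy is not enough. If $P$ is uniform on the $2d$ points $\pm\sqrt d\,e_j$, then $\E D_N\le\frac12\E\|P_N-P\|_1\le\sqrt{d/(2N)}$.
\item[2.] The ratio $N/d$ may grow arbitrarily slowly, or be a large constant. The limit at a fixed value of $N/d$ is a different problem, which we do not treat.
\end{itemize}

\subsection{Previous works}

\subsubsection{Empirical processes and projection pursuit}
Uniform convergence over half-spaces is a basic example in the theory of Vapnik and Chervonenkis \cite{VC}. The order $\sqrt{d/N}$ follows from the entropy bounds of Dudley \cite{Dudley} and Haussler \cite{Haussler}, and refined tail bounds are due to Talagrand \cite{Tal94}. Diaconis and Freedman \cite{DF} and Huber \cite{Huber} discussed the least Gaussian projection of a Gaussian sample. Bickel, Kur and Nadler \cite{BKN} and Montanari and Zhou \cite{MZ} studied it for $N$ proportional to $d$. The latter paper finds the exact maximal deviation in Wasserstein distance. For the Kolmogorov--Smirnov distance, these works give bounds with unspecified constants.

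\subsubsection{Perceptrons and spin glasses}
Cover \cite{Cover} showed that random labels can be fitted without error up to $N\approx2d$. The minimal error beyond this threshold was studied by the replica method in \cite{GD}, and continuous replica symmetry breaking was predicted in \cite{GR}. For spherical spin glasses, the Crisanti--Sommers formula \cite{CrS} was proved by Talagrand \cite{Tal06} and Chen \cite{Chen}. Its zero-temperature form, due to Chen and Sen \cite{CS} and to Jagannath and Tobasco \cite{JT}, is our main external input. The idea of reducing an optimization problem with many constraints per variable to a Gaussian spin glass is taken from Dembo, Montanari and Sen \cite{DMS} and Panchenko \cite{Pan}, who used it for cuts and for $K$-SAT.

\subsubsection{Marginals of log-concave measures}
By Klartag's central limit theorem \cite{K07}, most marginals of an isotropic log-concave measure are nearly Gaussian. This does not suffice here, because an exponentially small set of directions can carry the supremum. We use his bound on the Poincar\'e constant \cite{K23} to describe all directions at once.

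\subsection{Notations}
We write $|\cdot|$ for the Euclidean norm of a vector or a tensor, and $\|\cdot\|$ for the operator norm. The letter $g$ denotes a standard Gaussian vector and $\Phi$ the standard normal distribution function. The letters $C,c$ denote absolute positive constants which may change from line to line; other dependences are shown by subscripts. For a Gaussian process, $\E\sup$ means the supremum of $\E\max$ over finite subsets. Every half-space is a pointwise limit of half-spaces from a fixed countable family, so no measurability issue arises.

\subsection{Idea of proof}
\emph{The Gaussian field.} The Taylor coefficients of $\arcsin$ are nonnegative. Hence $B$ is a mixed spherical spin glass with a random external field, although a rough one. We truncate the series, apply the Parisi formula and control the remainder by chaining. The variational problem has an explicit solution, because the candidate minimizer must be concave on $[1/\sqrt2,1]$ and has its inflection point exactly at $1/\sqrt2$.

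\emph{Gaussian approximation.} After passing to a net of size $e^{O(d)}$, Lindeberg's method replaces the empirical process by a Gaussian one. The error is $o(\sqrt d)$ as soon as $N/d\to\infty$, for any $P$.

\emph{Universality.} Expected maxima are monotone in the increments, and a union of $e^{o(d)}$ pieces costs only $o(\sqrt d)$. For the upper bound it is therefore enough to split $\cH_d$ into $e^{o(d)}$ classes, on each of which $P(H\triangle H')$ is essentially dominated by $\rho$. In the log-concave case we show that the gradients of the higher cumulants form a set of polylogarithmic Gaussian width. After removing from $u$ its projection on a few of these gradients, what remains has negligible higher cumulants. The removed part acts as a random threshold, and a threshold can only decrease the increments.

\subsection{Organization of the paper}
Section \ref{sPre} collects the results that we quote. Theorem \ref{levy} is proved in Section \ref{sLevy}, and the Gaussian approximation in Section \ref{sGauss}. Section \ref{sReg} studies the geometry of half-spaces under the three assumptions. Section \ref{sMain} proves Theorem \ref{main}. Two central limit lemmas are proved in the Appendix.

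\section{Preliminaries}\label{sPre}

For the Sudakov--Fernique inequality, Sudakov's minoration, Gaussian concentration, Dudley's entropy bound, symmetrization and the bounded differences inequality, see \cite{BLM,LT}.

\subsection{Comparison of Gaussian maxima}
Part (a) of the next lemma is a one-sided form of Chatterjee's bound \cite{Ch05}.

\begin{lemma}\label{compare}
Let $G,G'$ be centered Gaussian processes on a finite set $T$.
\begin{itemize}
\item[(a)] If $\E(G_s-G_t)^2\le\E(G'_s-G'_t)^2+\eta$ for all $s,t$, then $\E\max G\le\E\max G'+\sqrt{\eta\log|T|}$.
\item[(b)] If $G$ has variances at most one and $T$ is the union of nonempty sets $T_1,\dots,T_J$, then $\E\max_TG\le\max_j\E\max_{T_j}G+\sqrt{2\log J}$.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), add independent $N(0,\eta/2)$ variables to the coordinates of $G'$ and apply the Sudakov--Fernique inequality. For (b), each $\max_{T_j}G-\E\max_{T_j}G$ is $1$-subgaussian by Gaussian concentration.
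\end{proof}

\subsection{Entropy and chaining}
Half-spaces in $\R^k$ have VC dimension $k+1$, which gives the following bound.

\begin{lemma}[\cite{Dudley,Haussler}]\label{entropy}
Let $Q$ be a probability measure on $\R^k$ and let $0<\delta\le1$. There is a family $\cN\subset\cH_k$ with $\log|\cN|\le Ck\log(2/\delta)$ such that every $H\in\cH_k$ satisfies $Q(H\triangle H')\le\delta^2$ for some $H'\in\cN$.
\end{lemma}

We call such a family a \emph{$\delta$-net for $Q$}. Dudley's bound will be used in the following crude form. Suppose that a centered process $Y$ has subgaussian increments for a pseudometric of diameter at most $r\le C$, with covering numbers at most $(C/x)^{Cd}$ at every scale $x\le r$. Then
\begin{equation}\label{chain}
\E\sup_{s,t}|Y_s-Y_t|\le C\sqrt d\int_0^r\sqrt{\log(C/x)}\,dx\le C\sqrt{dr}.
\end{equation}

\subsection{Ground state of spherical spin glasses}
Let $\mathcal C$ be the set of continuous, strictly positive, nonincreasing, concave functions on $[0,1]$.

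\begin{theorem}[\cite{CS,JT}]\label{parisi}
Let $\xi(q)=\sum_{p=1}^ma_pq^p$, where $m\ge3$, all $a_p\ge0$ and $a_m>0$. Let $Y$ be the centered Gaussian field on $\Sd$ with covariance $\xi(\ip uv)$. Then
\[
\lim_{d\to\infty}\frac{\E\max Y}{\sqrt d}=\inf_{\phi\in\mathcal C}\mathcal Q_\xi(\phi),\qquad
\mathcal Q_\xi(\phi)=\frac12\Big(\xi'(0)\phi(0)+\int_0^1\Big(\xi''\phi+\frac1\phi\Big)dq\Big).
\]
\end{theorem}

In the references, the linear term is a deterministic external field of strength $h$. Here it is $\sqrt{a_1}\ip gu$. By rotation invariance of the other terms and $\E\big||g|-\sqrt d\big|\le C$, this is equivalent to $h^2=a_1$.

\section{Maximum of L\'evy's Brownian motion}\label{sLevy}

Let $\xi(q)=\arcsin q=\sum_pa_pq^p$, and let $\xi_m$ be its Taylor polynomial of odd degree $m\ge3$. We have $a_p\ge0$, $a_1=1$ and
\[
\xi'(q)=(1-q^2)^{-1/2},\qquad \xi''(q)=q(1-q^2)^{-3/2}.
\]
Put $q_0=1/\sqrt2$, so that $q_0\xi'(q_0)=1$ and $\xi''(q_0)=2$. The substitution $q=\cos\theta$ and \eqref{kappa} give
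\[
\mathcal E:=1+\int_{q_0}^1\sqrt{\xi''(q)}\,dq=\sqrt{2\pi}\,\kappa .
\]

\begin{proposition}\label{variational}
As $m\to\infty$, $\inf_{\mathcal C}\mathcal Q_{\xi_m}\to\mathcal E$.
\end{proposition}

A formula of this shape appears in \cite{CS} for smooth mixtures such that $(\xi'')^{-1/2}$ is concave on all of $(0,1]$. Neither condition holds for $\arcsin$, so we argue directly.

\begin{proof}
\emph{Upper bound.} Let $f=(\xi'')^{-1/2}=q^{-1/2}(1-q^2)^{3/4}$. This function is decreasing, $f(q_0)=q_0$, and differentiation gives
\[
\frac{f''(q)}{f(q)}=\frac{3(1-2q^2)}{4q^2(1-q^2)^2}.
\]
Hence $\phi_*(q)=f(\max\{q,q_0\})$ is nonincreasing and concave, and $\phi_*+\epsilon\in\mathcal C$ for every $\epsilon>0$. Since $\xi_m''\le\xi''$,
\[
\mathcal Q_{\xi_m}(\phi_*+\epsilon)\le\frac12\big(q_0\xi'(q_0)+1\big)+\int_{q_0}^1\sqrt{\xi''}+\frac\epsilon2\xi_m'(1)=\mathcal E+\frac\epsilon2\xi_m'(1).
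\]
Letting $\epsilon\to0$ gives $\inf\mathcal Q_{\xi_m}\le\mathcal E$.

\emph{Lower bound.} For $0\le q\le q_0$,
\[
q\xi_m''-\xi_m'=-1+\sum_{p=3}^mp(p-2)a_pq^{p-1}\le q\xi''-\xi'=\frac{2q^2-1}{(1-q^2)^{3/2}}\le0 .
\]
So $\xi_m'(q)/q$ is nonincreasing on $(0,q_0]$. Put $\lambda_m=\xi_m'(q_0)/q_0$ and $w(q)=\xi_m'(q)-\lambda_mq$. Then $w\ge0$ on $[0,q_0]$ and $w(q_0)=0$. For $\phi\in\mathcal C$, integration by parts gives
\[
\xi_m'(0)\phi(0)+\int_0^{q_0}\xi_m''\phi=\lambda_m\int_0^{q_0}\phi-\int_0^{q_0}w\,d\phi\ge\lambda_m\int_0^{q_0}\phi .
\]
We now use $a\phi+1/\phi\ge2\sqrt a$ on both $[0,q_0]$ and $[q_0,1]$, and obtain
\[
\mathcal Q_{\xi_m}(\phi)\ge q_0\sqrt{\lambda_m}+\int_{q_0}^1\sqrt{\xi_m''}.
\]
The right side tends to $\mathcal E$, by $\lambda_m\to2$ and monotone convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{levy}]
In law, $\sqrt{2\pi}B=Y+Y'$, where $Y$ and $Y'$ are independent with covariances $\xi_m(\ip uv)$ and $(\xi-\xi_m)(\ip uv)$. The variance of $Y'$ is $r_m^2=\pi/2-\xi_m(1)$, which tends to zero. Its squared increments have mean at most $2\pi\rho$, so its covering numbers are at most $(C/x)^{2d}$. By Jensen's inequality and \eqref{chain},
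\[
\E\max Y\le\sqrt{2\pi}\,b_d\le\E\max Y+C\sqrt{dr_m}.
\]
Divide by $\sqrt d$, let $d\to\infty$ using Theorem \ref{parisi}, and then let $m\to\infty$ using Proposition \ref{variational}.
\end{proof}

\section{Gaussian approximation}\label{sGauss}

In this section $P$ is arbitrary. We treat together the three families of functions
\begin{equation}\label{three}
f_H(x,y)=\1_H(x)-P(H),\qquad f_H(x,y)=P(H)-\1_H(x),\qquad f_H(x,y)=y\big(\1_H(x)-\tfrac12\big).
\end{equation}
Fix one of them and set
\[
Z(H)=\frac1{\sqrt N}\sum_{i=1}^Nf_H(X_i,y_i),\qquad Z^*=\sup_{H\in\cH_d}Z(H).
\]
Each $f_H$ has mean zero and takes values in an interval of length one. Let $G$ be the centered Gaussian process with the same covariance as $Z$, and let $\cW(P)=\E\sup_HG(H)$. In all three cases,
\begin{equation}\label{incr}
P(H\triangle H')-\big(P(H)-P(H')\big)^2\le\E\big(G(H)-G(H')\big)^2\le P(H\triangle H').
\end{equation}
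Apply \eqref{chain} to $G(H)-G(H')$, indexed by the pairs with $P(H\triangle H')\le\delta^2$. Together with Lemma \ref{entropy}, this shows that every $\delta$-net $\cN$ for $P$ satisfies
\begin{equation}\label{Gnet}
0\le\cW(P)-\E\max_\cN G\le C\sqrt{d\delta}.
\end{equation}

\begin{proposition}\label{approx}
For every $P$ and all $N\ge d$,
\[
|\E Z^*-\cW(P)|\le C\sqrt d\,(d/N)^{1/8}.
\]
\end{proposition}

\begin{proof}
Let $\delta=(d/N)^{1/4}$, and let $\cN$ be a $\delta$-net for $P$.

\textbf{Step 1. Passing to the net.}
Let $\hat\delta^2$ be the supremum of $P_N(H\triangle H')$ over the pairs with $P(H\triangle H')\le\delta^2$. We symmetrize and apply \eqref{chain} conditionally on the points, using Lemma \ref{entropy} for $P_N$. For the class of all symmetric differences, with $r=1$, this gives
\[
\E\sup_{H,H'}|(P_N-P)(H\triangle H')|\le C\sqrt{d/N}.
\]
Hence $\E\hat\delta^2\le C\delta^2$. The same argument for the functions $\1_H-\1_{H'}$, with $r=2\hat\delta$, gives
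\begin{equation}\label{Znet}
0\le\E Z^*-\E\max_\cN Z\le C\sqrt d\;\E\hat\delta^{1/2}\le C\sqrt{d\delta}.
\end{equation}
For the third family in \eqref{three}, no symmetrization is needed in this last step.

\textbf{Step 2. Lindeberg replacement.}
We use Lindeberg's method with the soft maximum, as in \cite{Ch06}. Let $\beta=d^{1/3}N^{1/6}\le\sqrt N$ and
\[
F(z)=\beta^{-1}\log\sum_{H\in\cN}e^{\beta z_H},\qquad\text{so that}\qquad 0\le F(z)-\max_Hz_H\le\beta^{-1}\log|\cN|.
\]
Write $\langle\cdot\rangle_z$ for the average over $\cN$ with weights proportional to $e^{\beta z_H}$. The third derivative of $s\mapsto F(z+sh)$ is $\beta^2$ times the third central moment of $h$ under $\langle\cdot\rangle_{z+sh}$. By Jensen's inequality, its absolute value is at most
\[
8\beta^2\frac{\langle|h|^3e^{\beta sh}\rangle_z}{\langle e^{\beta sh}\rangle_z}\le8\beta^2\langle|h|^3e^{\beta sh}\rangle_z\,\langle e^{-\beta sh}\rangle_z .
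\]
Let $h$ be the vector $(N^{-1/2}f_H(X_i,y_i))_{H\in\cN}$, or a centered Gaussian vector with the same covariance. Each coordinate of $\sqrt Nh$ is bounded by one or is Gaussian with variance at most one. Since $\beta\le\sqrt N$, H\"older's inequality gives
\[
\E\big[|h_H|^3e^{\beta s(h_H-h_{H'})}\big]\le CN^{-3/2}\qquad\text{for all }H,H'\text{ and }0\le s\le1.
\]
So, if $z$ is independent of $h$, the third derivative has expected absolute value at most $C\beta^2N^{-3/2}$.

Replace the $N$ summands of $Z$ by Gaussian ones, one at a time. The Taylor terms of orders zero, one and two cancel in expectation. Therefore
\[
\big|\E\max_\cN Z-\E\max_\cN G\big|\le\frac{\log|\cN|}\beta+\frac{C\beta^2}{\sqrt N}\le C\sqrt d\,(d/N)^{1/6}\log(2/\delta).
\]
Together with \eqref{Gnet} and \eqref{Znet}, this proves the proposition.
\end{proof}

\section{Geometry of half-spaces}\label{sReg}

The laws of $D_N$ and $\mathrm{Err}_N$ are invariant under invertible affine maps. We may therefore assume that $P$ is \emph{normalized}: it is centered with identity covariance under Assumption \ref{aLC}, rotation invariant under Assumption \ref{aEll}, and equal to the product law itself under Assumption \ref{aProd}. The following property is all that we need from $P$.

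\begin{definition}
A law $P$ on $\R^d$ is \emph{$\eta$-regular} if the following two conditions hold.
\begin{itemize}
\item[(R1)] There are a partition of $\cH_d$ into at most $e^{\eta d}$ classes and a map $\hat v:\cH_d\to\Sd$ such that, for $H$ and $H'$ in the same class,
\[
P(H\triangle H')\le\rho\big(\hat v(H),\hat v(H')\big)+\eta .
\]
\item[(R2)] There is a set $A\subset\Sd$ of normalized surface measure at least $1/2$ such that, for $u,u'\in A$,
\[
\big|P(H(u,0))-\tfrac12\big|\le\eta,\qquad P\big(H(u,0)\triangle H(u',0)\big)\ge\rho(u,u')-\eta .
\]
\end{itemize}
\end{definition}

\begin{theorem}\label{regular}
For every $\eta\in(0,1)$ there is $d_0=d_0(\eta,L)$ such that, for $d\ge d_0$, every normalized law satisfying one of Assumptions \ref{aLC}--\ref{aProd} is $\eta$-regular.
\end{theorem}

We treat the three cases in turn. All $o(1)$ terms are uniform in $P$.

\subsection{Rotation invariant laws}

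\begin{lemma}\label{arcs}
Let $Q$ be rotation invariant on $\R^d$, $d\ge2$, with $Q(\{0\})=0$. For all $u,u'\in\Sd$ and $t\in\R$,
\[
Q\big(H(u,t)\triangle H(u',t)\big)\le\rho(u,u').
\]
For $t=0$ equality holds, and $Q(H(u,0))=1/2$.
\end{lemma}

\begin{proof}
Project on a plane containing $u$ and $u'$. Given its length, which is almost surely positive, the projection is uniform on a circle. The two half-spaces meet this circle in two arcs, possibly empty or full. One arc is the rotation of the other by the angle $\pi\rho(u,u')$. Each of the two set differences thus has angular length at most $\pi\rho(u,u')$, with equality for semicircles.
\end{proof}

\begin{proof}[Proof of Theorem \ref{regular} under Assumption \ref{aEll}]
Condition (R2) holds with $A=\Sd$. For (R1), classify $H=H(u,t)$ by $\lfloor P(H)/\eta\rfloor$ and put $\hat v(H)=u$. If $H'=H(u',t')$ is in the same class, then
\[
P\big(H(u',t)\triangle H(u',t')\big)=|P(H)-P(H')|\le\eta.
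\]
Lemma \ref{arcs} and the triangle inequality finish the proof.
\end{proof}

\subsection{Log-concave laws}
Let $X$ be centered and log-concave with identity covariance. For $u\in\Sd$, the variable $\ip uX$ has density at most one and satisfies $\E e^{c|\ip uX|}\le2$; see \cite{LV}. By Klartag's theorem \cite{K23}, the Poincar\'e inequality
\begin{equation}\label{poincare}
\operatorname{Var}F(X)\le\Lambda\,\E|\nabla F(X)|^2
\end{equation}
holds for $d\ge2$ with $1\le\Lambda\le C\log d$.

Let $\Psi(\theta)=\log\E e^{\ip\theta X}$, and let $K_p=\nabla^p\Psi(0)$ be the $p$-th cumulant tensor. Thus $K_p(a_1,\dots,a_p)$ is the joint cumulant of $\ip{a_1}X,\dots,\ip{a_p}X$. For $m\ge3$, define the symmetric set
\[
\cK_m=\big\{K_p(\,\cdot\,,a_2,\dots,a_p):\ 3\le p\le m,\ |a_2|,\dots,|a_p|\le1\big\}\subset\R^d,
\]
and put $\|v\|_m=\sup_{w\in\cK_m}\ip vw$. The key estimate says that this set is small.

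\begin{proposition}\label{width}
The set $\cK_m$ lies in the ball of radius $C_m(\log d)^m$, and $\E\|g\|_m\le C_m(\log d)^m$.
\end{proposition}

It yields the decomposition announced in the introduction.

\begin{proposition}\label{decompose}
Fix $m$ and put $\epsilon=d^{-1/10}$. There is a family of at most $\exp(d^{2/5+o(1)})$ subspaces of $\R^d$, each of dimension at most $d^{1/5+o(1)}$, with the following property. Every $u\in\Sd$ can be written, for some member $E$ of the family, as
\[
u=h+v,\qquad h\in E,\qquad v\perp E,\qquad\|v\|_m\le2\epsilon .
\]
\end{proposition}

The use of a set of gradients of small complexity follows Chatterjee and Dembo \cite{CD} and Eldan \cite{Eldan}. The greedy construction is that of Frieze and Kannan \cite{FK}. Polynomials like the $A_p$ below were used together with the Poincar\'e inequality by Liu and Li \cite{LL}.

\begin{proof}[Proof of Proposition \ref{width}]
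Define symmetric tensors $A_p(x)$, polynomial in $x$, by the expansion at $\theta=0$
\begin{equation}\label{appell}
e^{\ip\theta x-\Psi(\theta)}=\sum_{p\ge0}\frac1{p!}\ip{A_p(x)}{\theta^{\otimes p}}.
\end{equation}
Then $A_0=1$, $A_1(x)=x$ and $A_2(x)=x\otimes x-I$. Taking expectations shows that $\E A_p(X)=0$ for $p\ge1$. Differentiating in $x_i$ shows that, for a symmetric tensor $T$,
\[
\partial_i\ip{A_p}T=p\,\ip{A_{p-1}}{T(e_i,\cdot)}.
\]
So \eqref{poincare} and induction on $p$ give
\begin{equation}\label{appellvar}
\E\ip{A_p(X)}T^2\le\Lambda^p(p!)^2|T|^2 .
\end{equation}
This holds for all tensors $T$, since symmetrization is an orthogonal projection.

For $j=1,2$, let $K_p^{(j)}$ denote $K_p$ viewed as an operator from $(\R^d)^{\otimes(p-j)}$ to $(\R^d)^{\otimes j}$. We have
\[
\E\big[Xe^{\ip\theta X-\Psi(\theta)}\big]=\nabla\Psi(\theta),\qquad
\E\big[X\otimes X\,e^{\ip\theta X-\Psi(\theta)}\big]=\nabla^2\Psi(\theta)+\nabla\Psi(\theta)\otimes\nabla\Psi(\theta).
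\]
Compare the terms of degree $p\ge1$ in $\theta$, using \eqref{appell}. For symmetric $T$ of order $p$, we get
\begin{align*}
\E\big[A_1(X)\ip{A_p(X)}T\big]&=K_{p+1}^{(1)}T,\\
\E\big[A_2(X)\ip{A_p(X)}T\big]&=K_{p+2}^{(2)}T+\sum_{j=1}^{p-1}\binom pj\big(K_{j+1}^{(1)}\otimes K_{p-j+1}^{(1)}\big)T .
\end{align*}
The first identity, Cauchy--Schwarz and \eqref{appellvar} give $\|K_{p+1}^{(1)}\|\le p!\Lambda^{p/2}$. The second then gives
\[
\|K_{p+2}^{(2)}\|\le2\,p!\,\Lambda^{p/2+1}+(p-1)\,p!\,\Lambda^{p/2}.
\]
The first of these two bounds proves the claim about the radius.

For $3\le p\le m$, view $M_i=K_p(e_i,\cdot)$ as a $d\times d^{p-2}$ matrix. By the symmetry of $K_p$,
\[
\Big\|\sum_iM_iM_i^{\mathsf T}\Big\|=\|K_p^{(1)}\|^2,\qquad
\Big\|\sum_iM_i^{\mathsf T}M_i\Big\|=\|K_p^{(2)}\|^2 .
\]
Let $s^2$ be the larger of these two numbers. The inequality for Gaussian matrix series \cite[Theorem 4.1.1]{Tropp} states that
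\[
\E\Big\|\sum_ig_iM_i\Big\|\le s\sqrt{2\log(d+d^{p-2})}.
\]
The right side is at most $C_p\Lambda^{p/2}\sqrt{\log d}$. Finally, $|K_p(g,a_2,\dots,a_p)|\le\|\sum_ig_iM_i\|$ when all $|a_j|\le1$. Summing over $p$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{decompose}]
Let $R=C_m(\log d)^m$ be the bound in Proposition \ref{width}. Let $\cK'$ be a maximal $\epsilon$-separated subset of $\cK_m$. By Sudakov's minoration, $\log|\cK'|\le CR^2/\epsilon^2$.

Given $u$, start with $E=\{0\}$, and write $\Pi_E$ for the orthogonal projection on $E$. As long as some $w\in\cK'$ satisfies $|\ip{u-\Pi_Eu}w|>\epsilon$, replace $E$ by the span of $E$ and $w$. Each step increases $|\Pi_Eu|^2$ by at least $\epsilon^2/R^2$. The procedure therefore stops after at most $R^2/\epsilon^2=d^{1/5+o(1)}$ steps. At that point $v=u-\Pi_Eu$ satisfies $\|v\|_m\le2\epsilon$, because $|v|\le1$ and $\cK'$ is an $\epsilon$-net of $\cK_m$. The number of subspaces that can occur is at most $(1+|\cK'|)^{R^2/\epsilon^2}$.
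\end{proof}

Small cumulants are turned into a coupling by the method of moments. The following lemma is proved in the Appendix.

\begin{lemma}\label{moments}
For every $\zeta>0$ there is $m\ge3$ with the following property, in every dimension and for every $X$ as above. Let $h,v,v'$ have norm at most one. Suppose that $h$ is orthogonal to $v$ and $v'$, and that $\|v\|_m,\|v'\|_m\le1/m$. Let $W$ be a copy of $\ip hX$ independent of $g$. Then the vectors
\[
\big(\ip hX,\ip vX,\ip{v'}X\big)\qquad\text{and}\qquad\big(W,\ip vg,\ip{v'}g\big)
\]
can be coupled so that their distance is at most $\zeta$ with probability at least $1-\zeta$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{regular} under Assumption \ref{aLC}]
Put $\zeta=\eta/14$, take $m$ from Lemma \ref{moments}, and let $\epsilon=d^{-1/10}$.

\textbf{Step 1. The partition.}
For $H=H(u,t)$, write $u=h+v$ with $h\in E$, as in Proposition \ref{decompose}. Let $\hat v(H)=\hat v$ be a unit vector with $v=|v|\hat v$. We classify $H$ by three items:
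\begin{itemize}
\item the subspace $E$;
\item a point nearest to $h$ in a fixed $\epsilon$-net of the unit ball of $E$, of size at most $(3/\epsilon)^{\dim E}$;
\item the cell containing $t$ in a partition of $\R$ into $(-\infty,-1/\epsilon)$, $(1/\epsilon,\infty)$ and at most $C/\epsilon^2$ intervals of length at most $\epsilon$.
\end{itemize}
The number of classes is at most $\exp(d^{2/5+o(1)})\le e^{\eta d}$.

\textbf{Step 2. Condition (R1).}
Let $H=H(u,t)$ and $H'=H(u',t')$ be in the same class, with $u'=h'+v'$. If $t$ and $t'$ lie in an unbounded cell, then $P(H\triangle H')\le2\epsilon^2$ by Chebyshev's inequality. Otherwise,
\[
|t-t'|\le\epsilon,\qquad|h-h'|\le2\epsilon,\qquad\big||v|-|v'|\big|\le\big||h|^2-|h'|^2\big|^{1/2}\le2\sqrt\epsilon .
\]
Both $v$ and $v'$ are orthogonal to $E$, so Lemma \ref{moments} applies to $h,v,v'$ for large $d$. On the coupling space, put
\[
S=\ip uX,\qquad S'=\ip{u'}X,\qquad\tilde S=W+|v|\ip{\hat v}g,\qquad\tilde S'=W+|v|\ip{\hat v'}g .
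\]
The variable $\ip{h'-h}X+(|v'|-|v|)\ip{\hat v'}g$ has $L^2$ norm at most $2\epsilon+2\sqrt\epsilon$. Hence, for large $d$ and outside an event of probability $2\zeta$,
\[
|S-\tilde S|\le2\zeta,\qquad|(S'-t')-(\tilde S'-t)|\le4\zeta .
\]
Since $S$ and $S'$ have densities at most one, it follows that
\begin{equation}\label{indicators}
\P\Big(\big(\1_{S\le t},\1_{S'\le t'}\big)\ne\big(\1_{\tilde S\le t},\1_{\tilde S'\le t}\big)\Big)\le14\zeta=\eta .
\end{equation}
If $v=0$, then $\tilde S=\tilde S'$. Otherwise, given $W$, the events $\{\tilde S\le t\}$ and $\{\tilde S'\le t\}$ are half-spaces for $g$ with normals $\hat v,\hat v'$ and a common threshold. By Lemma \ref{arcs}, their symmetric difference has probability at most $\rho(\hat v,\hat v')$. With \eqref{indicators}, this proves (R1).

\textbf{Step 3. Condition (R2).}
Let $A=\{u\in\Sd:\|u\|_m\le1/m\}$. The average of $\|u\|_m$ over the sphere is $\E\|g\|_m/\E|g|$, which tends to zero by Proposition \ref{width}. So $A$ has measure at least $1/2$ for large $d$. For $u,u'\in A$, the proof of \eqref{indicators} applies with $h=h'=0$ and $t=t'=0$. Condition (R2) now follows from the equality case of Lemma \ref{arcs}.
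\end{proof}

\subsection{Product laws}
Let $X=(X^1,\dots,X^d)$ have the product law of Assumption \ref{aProd}. We split $u$ into its large and small coordinates, as is usual for linear threshold functions \cite{Servedio}. The following standard estimate is proved in the Appendix.

\begin{lemma}\label{clt}
If $v,v'$ are unit vectors whose coordinates are at most $\tau$ in absolute value, then for all $s,s'\in[-\infty,\infty]$,
\[
\big|\P(\ip vX\le s,\ip{v'}X\le s')-\P(\ip vg\le s,\ip{v'}g\le s')\big|\le C(L\tau)^{1/4}.
\]
\end{lemma}

We also need an anticoncentration bound. Let $q(Y,\lambda)$ be the supremum of $\P(Y\in I)$ over closed intervals $I$ of length $\lambda$. The Kolmogorov--Rogozin inequality \cite{Rogozin} states that, for independent $Y_j$,
\[
q\Big(\sum_jY_j,\lambda\Big)\le C\Big(\sum_j\big(1-q(Y_j,\lambda)\big)\Big)^{-1/2}.
\]
Let $\Delta$ be the difference of two independent copies of $X^j$. By H\"older's inequality,
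\[
2=\E\Delta^2\le1+(8L)^{2/3}\P(|\Delta|>1)^{1/3}.
\]
Hence $q(X^j,1)^2\le1-(8L)^{-2}$. It follows that, if $|J|=k$ and $|u_j|\ge a>0$ for $j\in J$, then
\begin{equation}\label{anti}
q\Big(\sum_{j\in J}u_jX^j,a\Big)\le C_Lk^{-1/2}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{regular} under Assumption \ref{aProd}]
The set $A=\{u\in\Sd:\max_j|u_j|\le d^{-1/4}\}$ has measure $1-o(1)$. It satisfies (R2) by Lemmas \ref{clt} and \ref{arcs}.

For (R1), put $k=\lceil\sqrt d\rceil$. Given $H=H(u,t)$, let $J$ index $k$ coordinates of $u$ of largest absolute value. Put $a=\min_{j\in J}|u_j|$ and $r=|u_{J^c}|$. We claim that $H$ agrees, up to $P$-measure $o(1)$, with a set
\begin{equation}\label{form}
\{x:\ip{\hat v}x\le s(x_J)\}.
\end{equation}
Here $\hat v$ is a unit vector supported on $J^c$ with $\max_j|\hat v_j|\le k^{-1/4}$. The function $s$ takes values in $[-\infty,\infty]$, and $U=\{(x_J,z):z\le s(x_J)\}$ is a half-space of $\R^{k+1}$.

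If $r>k^{1/4}a$, take $\hat v=u_{J^c}/r$ and $s(x_J)=(t-\ip{u_J}{x_J})/r$. Then \eqref{form} is exactly $H$.

Otherwise, take $\hat v$ constant on $J^c$. Put $s=\infty$ where $\ip{u_J}{x_J}\le t$, and $s=-\infty$ elsewhere. If $a=0$, then $r=0$ and \eqref{form} is again $H$. If $a>0$, Chebyshev's inequality and \eqref{anti} bound the error by
\[
\P\big(|\ip{u_{J^c}}{X_{J^c}}|>k^{3/8}a\big)+\P\big(|\ip{u_J}{X_J}-t|\le k^{3/8}a\big)\le k^{-1/4}+C_Lk^{-1/8}.
\]
This proves the claim.

Let $Q_J$ be the product of the law of $X_J$ and $N(0,1)$. Classify $H$ by $J$ and by an element nearest to $U$ in a fixed $k^{-1}$-net for $Q_J$. By Lemma \ref{entropy}, there are at most $\binom dk(2k)^{Ck}=e^{o(d)}$ classes. For $H,H'$ in the same class, condition on $X_J$ and apply Lemmas \ref{clt} and \ref{arcs}. This gives
\[
P(H\triangle H')\le\rho(\hat v,\hat v')+\E\big|\Phi(s(X_J))-\Phi(s'(X_J))\big|+o(1).
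\]
The expectation equals $Q_J(U\triangle U')$, which is at most $2k^{-2}$.
\end{proof}

\section{Proof of the main theorem}\label{sMain}

\begin{proof}[Proof of Theorem \ref{main}]
Fix one of the families in \eqref{three}, and fix $\delta,\eta\in(0,1)$. We may assume that $P$ is normalized. By Theorem \ref{regular}, it is $\eta$-regular for large $d$.

\textbf{Step 1. Upper bound on $\cW(P)$.}
Let $\cN$ be a $\delta$-net for $P$, and split it according to the classes in (R1). On each piece, \eqref{incr} shows that the squared increments of $G(H)$ exceed those of $B(\hat v(H))$ by at most $\eta$ in mean. The two parts of Lemma \ref{compare} and \eqref{Gnet} give
\begin{equation}\label{upper}
\cW(P)\le b_d+C\sqrt{\eta d\log(2/\delta)}+\sqrt{2\eta d}+C\sqrt{d\delta}.
\end{equation}

\textbf{Step 2. Lower bound on $\cW(P)$.}
Let $\cM\subset\Sd$ be a $\delta$-net for the metric $\sqrt\rho$, with $\log|\cM|\le Cd\log(2/\delta)$. As in \eqref{Gnet},
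\[
\E\max_\cM B\ge b_d-C\sqrt{d\delta}.
\]
Take $J=\lfloor\log_2|\cM|\rfloor+1$ independent uniform rotations, and let $A$ be the set in (R2). The probability that some point of $\cM$ is sent into $A$ by none of the rotations is at most $|\cM|2^{-J}<1$. So $\cM$ is a union of at most $J$ sets, each of which has a rotated copy inside $A$. Since $B$ is isotropic, Lemma \ref{compare}(b) yields a set $\cM'\subset A$ with $|\cM'|\le|\cM|$ and
\[
\E\max_{\cM'}B\ge\E\max_\cM B-\sqrt{2\log J}.
\]
For $u,u'\in\cM'$, condition (R2) and \eqref{incr} give
\[
\rho(u,u')\le\E\big(G(H(u,0))-G(H(u',0))\big)^2+5\eta .
\]
Hence, by Lemma \ref{compare}(a),
\begin{equation}\label{lower}
\cW(P)\ge b_d-C\sqrt{d\delta}-\sqrt{2\log J}-C\sqrt{\eta d\log(2/\delta)},\qquad J\le Cd\log(2/\delta).
\end{equation}

\textbf{Step 3. Conclusion.}
Choose first $\delta$ and then $\eta$ small in terms of $\e$. By \eqref{upper}, \eqref{lower} and Theorem \ref{levy}, we have $|\cW(P)-\kappa\sqrt d|\le\e\sqrt d/4$ for all large $d$. By Proposition \ref{approx}, there is then $M=M(\e,L)$ such that
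\[
|\E Z^*-\kappa\sqrt d|\le\e\sqrt d/2\qquad\text{whenever }d\ge M\text{ and }N\ge Md.
\]
Changing one pair $(X_i,y_i)$ changes $Z^*$ by at most $N^{-1/2}$. The bounded differences inequality gives
\[
\P\big(|Z^*-\kappa\sqrt d|>\e\sqrt d\big)\le2e^{-\e^2d/2}.
\]
Now $\sqrt ND_N$ is the larger of the values of $Z^*$ for the first two families in \eqref{three}, and $\sqrt N(\frac12-\mathrm{Err}_N)$ is its value for the third. A union bound over the three families completes the proof.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{moments}]
By Strassen's theorem, it suffices to show that the L\'evy--Prokhorov distance between the two laws is less than $\zeta$ when $m$ is large. Suppose not, and choose a counterexample for each $m$ in an unbounded sequence. Let $Y_m$ be the first vector in the statement and $\tilde Y_m$ the second.

The coordinates of $Y_m$ have uniformly bounded exponential moments. Along a subsequence, $Y_m$ therefore converges in law, and with all its moments, to a centered vector $(W,V,V')$. The Laplace transform of this vector is finite near the origin.

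By hypothesis, $W$ is uncorrelated with $V$ and $V'$. Moreover, every joint cumulant of order at least three which involves $V$ or $V'$ vanishes. Near the origin, the logarithm of the Laplace transform is thus the sum of a function of the first variable and a quadratic form in the other two. So $(V,V')$ is Gaussian and independent of $W$.

The last two coordinates of $\tilde Y_m$ have the same covariance as those of $Y_m$, and the first coordinates have the same law. Hence $\tilde Y_m$ converges to the same limit, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{clt}]
We may assume that $s$ and $s'$ are finite. Fix a smooth function $\chi$ with $\1_{(-\infty,0]}\le\chi\le\1_{(-\infty,1]}$. For $\lambda>0$, put
\[
F(x)=\chi\Big(\frac{\ip vx-s}\lambda\Big)\chi\Big(\frac{\ip{v'}x-s'}\lambda\Big).
\]
Then $|\partial_j^3F|\le C\lambda^{-3}(|v_j|+|v'_j|)^3$. Replacing the coordinates of $X$ by Gaussian ones, one at a time, gives $|\E F(X)-\E F(g)|\le CL\tau\lambda^{-3}$. Moving $s$ and $s'$ by $\lambda$ changes the Gaussian probability by at most $C\lambda$. Therefore
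\[
\P(\ip vX\le s,\ip{v'}X\le s')\le\P(\ip vg\le s,\ip{v'}g\le s')+CL\tau\lambda^{-3}+C\lambda .
\]
The reverse inequality follows in the same way, with $s-\lambda$ and $s'-\lambda$ in the definition of $F$. Take $\lambda=(L\tau)^{1/4}$.
\end{proof}

\end{document}
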